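\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[round]{natbib}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Sr}{\overline{\mathcal{S}}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title[Occurrence obstructions without padding]{Generators for the plethysm semigroup\\ and occurrence obstructions without padding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $m\geq 11$, the partitions with at most $N$ parts that occur in the plethysms $h_d[h_m]$, $d\geq 0$, form a semigroup generated by partitions of size polynomial in $m$ and $N$.

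The proof uses reduced semigroups, which describe the partitions whose first $k$ rows are long, and an effective criterion for returning from the reduced semigroups to the original one.

As an application, every irreducible representation that occurs in the coordinate ring of the forms of degree $m$ in $N$ variables already occurs for the sums of $(mN)^{40}$ powers of linear forms. Hence occurrence obstructions cannot prove superpolynomial lower bounds in the padding--free formulations of Geometric Complexity Theory. Neither can multiplicity obstructions, unless both multiplicities are at least $m^m$.

\medskip

\noindent {\bf R\'esum\'e.}
Pour $m\geq 11$, le semi--groupe des partitions de longueur au plus $N$ qui apparaissent dans les pl\'ethysmes $h_d[h_m]$ est engendr\'e par des partitions de taille polynomiale en $m$ et $N$. La preuve passe par des semi--groupes r\'eduits. Il en r\'esulte que les obstructions d'occurrence ne peuvent fournir aucune borne inf\'erieure superpolynomiale dans les formulations homog\`enes de la th\'eorie g\'eom\'etrique de la complexit\'e.
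\end{abstract}

\maketitle

\section*{Introduction}

A central problem in algebraic complexity is to prove that the permanent is hard to compute. \citet{MS1,MS2} proposed to attack it with representation theory. Let $X$ be the orbit closure of a form under the general linear group, and let $Z$ be a variety, stable under the group, that contains all forms of small complexity. If $X\subset Z$ then $\CC[X]$ is a quotient of $\CC[Z]$, so that
\[
\mult_\lambda(X)\leq \mult_\lambda(Z)
\]
for the multiplicities of all irreducible representations. A partition $\lambda$ violating this inequality is a \emph{multiplicity obstruction}, and it proves a lower bound. It is an \emph{occurrence obstruction} if moreover $\mult_\lambda(Z)=0$.

In the original formulation $Z$ is the orbit closure of the $n\times n$ determinant. The $m\times m$ permanent must then be \emph{padded}, that is, multiplied by the $(n-m)$--th power of a variable. \citet{KL} observed that padding forces the first row of $\lambda$ to be very long. \citet{IP} used this to rule out obstructions given by vanishing Kronecker coefficients, and \citet{BIP} used it to prove that there is no occurrence obstruction at all when $n\geq m^{25}$.

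Padding can be avoided. Following \citet{Nisan}, one may replace the determinant with an iterated matrix product, or with the trace of the $m$--th power of an $r\times r$ matrix. These forms have the same degree as the permanent, and the shape of $\lambda$ is no longer constrained. This formulation was studied by \citet{GIP}, and other homogeneous formulations by \citet{DGIJL}. For the trace of a matrix power, \citet{GIP} ruled out the obstructions that can be detected in the ring of functions on the \emph{orbit}. Such functions need not extend to the orbit closure, and the following question has, as far as we know, remained open: can occurrence obstructions prove superpolynomial lower bounds once the padding is removed?

The question leads to the \emph{plethysm semigroup}, formed by the partitions with at most $N$ parts that occur in some $h_d[h_m]$. For even $m$ it contains a multiple of every partition \citep{BCI}, but its holes are poorly understood, and it is among holes that occurrence obstructions are to be expected \citep[see][]{BHI}. \citet{DIP} computed generators for $(m,N)=(6,3)$ and $(7,4)$, and deduced that two particular separations admit no occurrence obstruction. We know of no earlier polynomial bound on the generators in general. Bounds for rings of invariants cannot be expected to give one: for quadruples of cubic forms, generators of exponential degree are needed \citep{DM}.

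This article proves such a bound (Theorem \ref{thm:generators}). The plan is taken from \citet{BOR}, who found all the vanishing Kronecker coefficients indexed by two two--row shapes. They first describe the much simpler reduced coefficients of \citet{Murnaghan}, obtained by making the first rows long, and then return to the original coefficients. We follow the same route for plethysm, with two changes. Since $\lambda$ is arbitrary, we need a reduced object for every number $k$ of long rows. And since an alternating sum such as theirs does not easily show that a coefficient is nonzero, we return by constructing covariants of small degree (Theorem \ref{thm:return}). The closest earlier construction is that of \citet{IK}, who extend highest weight vectors from the orbit of $x_1^m+\cdots+x_k^m$ to its closure by adding a rectangle of controlled width to the partition. The stabilizer of this form restricts the partitions obtained in that way. We remove the restriction by perturbing the form.

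As an application, we answer the above question in the negative, for all forms and for all models that contain the sums of powers of linear forms (Theorem \ref{thm:obstructions} and Corollary \ref{cor:models}). The same statement excludes the multiplicity obstructions with small multiplicities.

\section{The plethysm semigroup}\label{sec:semigroup}

We first state the results precisely. Let $E=\CC^N$, with basis $e_1,\ldots,e_N$ and dual basis $x_1,\ldots,x_N$. A form of degree $m$ is identified with a symmetric tensor in $S^mE\subset E^{\otimes m}$. The positions of a tensor are called its \emph{legs}. Unless otherwise stated, partitions have at most $N$ parts. They are added part by part. Set $\omega_k=(1^k)$ and let $c_k(\lambda)$ be the number of columns of $\lambda$ of height $k$, so that $\lambda=\sum_k c_k(\lambda)\,\omega_k$.

\begin{definition}
Let $W$ be a polynomial representation of $\GL(E)$. A polynomial function $F$ on $W$ \emph{has highest weight $\lambda$} if
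\[
F(bw)=b_{11}^{\lambda_1}\cdots b_{NN}^{\lambda_N}\,F(w)
\]
for all $w\in W$ and all invertible lower triangular matrices $b$. If $Z\subset W$ is closed and stable under $\GL(E)$, then $\mult_\lambda(Z)$ is the dimension of the space of the restrictions of these functions to $Z$.
\end{definition}

By complete reducibility, $\mult_\lambda(Z)$ is the multiplicity in $\CC[Z]$ of the dual of the Schur module $S_\lambda E$.

\begin{remark}\label{rem:tableau}
Suppose that $W$ is a direct sum of symmetric powers $S^jE$ with $j\geq 1$. Take a tensor product of components of $w\in W$, repetitions allowed, with $|\lambda|$ legs in all. Place the legs bijectively in the boxes of $\lambda$, and contract the legs in each column with $x_1\wedge\cdots\wedge x_i$, where $i$ is the height of the column. We call the resulting function of $w$ a \emph{tableau function of shape $\lambda$}, and the chosen components its \emph{factors}. By Schur--Weyl duality, the tableau functions of shape $\lambda$ span the functions of highest weight $\lambda$.
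\end{remark}

Set $a_\lambda=\mult_\lambda(S^mE)$. This is the coefficient of $s_\lambda$ in $h_d[h_m]$ when $|\lambda|=dm$, and it is zero when $m$ does not divide $|\lambda|$. Highest weights add when functions are multiplied, so
\[
\Sg=\{\lambda \,|\, a_\lambda>0\}
\]
is a semigroup. It contains the empty partition.

\begin{theorem}\label{thm:generators}
Let $m\geq 11$. There are positive integers $L_k<2mk$, for $k=1,\ldots,N$, such that $L_k\,\omega_k\in\Sg$ and every $\lambda\in\Sg$ can be written
\begin{equation}\label{eq:decomposition}
\lambda=\mu+\sum_{k=1}^N t_kL_k\,\omega_k,
\qquad\text{with}\quad \mu\in\Sg,\quad |\mu|<m^{12}N^{39},
\end{equation}
where the $t_k$ are nonnegative integers. In particular, $\Sg$ is generated by its elements of size less than $m^{12}N^{39}$.
\end{theorem}

Let $\sigma_r\subset S^mE$ be the closure of the set of all sums $v_1^{\otimes m}+\cdots+v_r^{\otimes m}$. It is the irreducible variety of the forms of border Waring rank at most $r$.

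\begin{theorem}\label{thm:obstructions}
Let $m$ and $N$ be any positive integers and $r\geq (mN)^{40}$. For every partition $\lambda$,
\[
\mult_\lambda(\sigma_r)\geq\min(a_\lambda,\,m^m).
\]
In particular, every $\lambda\in\Sg$ occurs in $\CC[\sigma_r]$.
\end{theorem}

\begin{remark}\label{rem:low}
The link between the two theorems is the following classical fact, used in the same way by \citet{BIP}. A nonzero homogeneous polynomial $F$ of degree $d\leq r$ does not vanish identically on $\sigma_r$. Indeed, the coefficient of $t_1\cdots t_d$ in $F(\sum_{i\leq d} t_iv_i^{\otimes m})$ is $d!$ times the polarization of $F$ evaluated at $(v_1^{\otimes m},\ldots,v_d^{\otimes m})$, and the powers $v^{\otimes m}$ span $S^mE$.
\end{remark}

In Sections \ref{sec:reduced} to \ref{sec:covariants} we assume that $m\geq 11$.

\section{Long rows and reduced plethysm semigroups}\label{sec:reduced}

In this section we introduce the reduced semigroups, and show that most of the short columns of their elements can be deleted.

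Fix $k$ with $1\leq k\leq N$. Write $E=V\oplus Y$, where $V$ is spanned by the first $k$ basis vectors and $Y$ by the others. Set
\[
D_k=\dim S^{m-1}V=\binom{k+m-2}{m-1}.
\]
The sequence $(D_k)$ is increasing, with $D_1=1$, $D_2=m$ and $D_k\geq\binom{k+3}{4}\geq k^2$.

\begin{definition}
The \emph{$k$--th reduced plethysm semigroup} $\Sr_k$ is the set of the highest weights of the nonzero functions on the following representation of $\GL(Y)$:
\[
W_k=Y^{\oplus(D_k-k)}\oplus\bigoplus_{j=2}^m\,(S^jY)^{\oplus \dim S^{m-j}V}.
\]
\end{definition}

The elements of $\Sr_k$ have at most $N-k$ parts. For $k=N$ there is only the empty partition. For $k=1$ we have $W_1=S^2Y\oplus\cdots\oplus S^mY$, and $\Sr_1$ is the support of the stable plethysm coefficients obtained by lengthening the first row \citep[see][]{Weintraub,CT,Brion}.

\begin{lemma}\label{lemma:trim}
Let $\tau\in\Sr_k$ and $0\leq h\leq\min(D_k,N)-k$. Call a column of $\tau$ \emph{short} if its height is at most $h$, and \emph{long} otherwise. Let $s$ be the number of boxes in the long columns. Then one can protect at most $ms$ short columns, in such a way that deleting any set of unprotected short columns from $\tau$ leaves an element of $\Sr_k$.
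\end{lemma}

\begin{proof}
Among the components of $w\in W_k$ there are $h$ vectors $v_1,\ldots,v_h\in Y$. Let $\pi:Y\to\CC^h$ be the projection on the first $h$ coordinates. Choose a nonzero tableau function of shape $\tau$. Choose a point $w$ at which it does not vanish and at which $\pi v_1,\ldots,\pi v_h$ form a basis of $\CC^h$.

Mark the factors that have a leg in a long column. There are at most $s$ of them, and each has at most $m$ legs. Protect the short columns that contain a leg of a marked factor.

An unmarked factor, say in $S^jY$, has all its legs in short columns. So only its image under $\pi^{\otimes j}$ matters. At the point $w$, expand this image in the basis of the tensors $\pi v_{i_1}\otimes\cdots\otimes\pi v_{i_j}$. Do so for all unmarked factors. At least one term of the resulting sum is nonzero. Up to a scalar, this term is the value at $w$ of a new tableau function of shape $\tau$, whose factors are the marked factors and some of the vectors $v_i$.

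In the new function, each unprotected short column contains only vectors $v_i$. It thus contributes a determinant that factors out. Removing any of these determinants leaves a nonzero tableau function of the required shape.
\end{proof}

\section{From the reduced semigroups to the plethysm semigroup}\label{sec:return}

For a partition $\lambda$, set $\lambda_{>k}=(\lambda_{k+1},\ldots,\lambda_N)$ and
\[
\delta_k(\lambda)=\sum_{i<k}(\lambda_i-\lambda_k)+\sum_{i>k}\lambda_i .
\]
This is the number of boxes of $\lambda$ outside the rectangle $\lambda_k\,\omega_k$.

\begin{theorem}\label{thm:return}
Let $1\leq k\leq N$.
\begin{itemize}
\item[(i)] If $\lambda\in\Sg$ then $\lambda_{>k}\in\Sr_k$.
\item[(ii)] Conversely, if $\lambda_{>k}\in\Sr_k$, if $m$ divides $|\lambda|$, and if
\[
\lambda_k\geq 100\,m^2k^4\,(\delta_k(\lambda)+1),
\]
then $\lambda\in\Sg$.
\end{itemize}
\end{theorem}

The main tool is the proposition below, which is proved in Section \ref{sec:covariants}. Let $P$ be a nonzero polynomial on $S^mV$ such that
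\begin{equation}\label{eq:P}
P(bg)=\det(b)^L\,P(g)\qquad\text{for all } b\in\GL(V),\ g\in S^mV,
\end{equation}
and let $\Omega$ be the set where $P\neq 0$. A \emph{covariant with pole order at most $t$} is a $\GL(V)$--equivariant map, from $\Omega$ to a space $V^{\otimes a}\otimes (V^*)^{\otimes a'}$, whose product with $P^t$ is polynomial.

\begin{proposition}\label{prop:covariants}
There exist a positive multiple $L=L_k$ of $m$, with $L<2mk$, and a nonzero polynomial $P$ fulfilling \eqref{eq:P}, for which the following holds.
\begin{itemize}
\item[(a)] There is a covariant $g\mapsto g^*\in S^mV^*$, with pole order at most $1$, such that the contraction of $g$ with $g^*$ along $m-1$ legs is the identity of $V$.
\item[(b)] There are $k^2$ covariants $\Omega\to\End(V)$, with pole order at most $20k$, whose values at some point of $\Omega$ form a basis of $\End(V)$.
\item[(c)] If $k\geq2$, there are $m^m$ linearly independent covariants $\Omega\to\CC$ with pole order at most $5m^4$.
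\end{itemize}
\end{proposition}

For $f\in S^mE$, let $f_{(j)}\in S^{m-j}V\otimes S^jY$ be the component of $f$ whose first $m-j$ legs are in $V$ and whose last $j$ legs are in $Y$. These components are linear coordinates on $S^mE$. The function $f\mapsto P(f_{(0)})$ has highest weight $L_k\,\omega_k$. Therefore $L_k\,\omega_k\in\Sg$.

We now use (a) to put $f$ in a normal form, in the manner of the local structure theorem of \citet{BLV}. For $B\in\Hom(V,Y)$, let $u_B\in\GL(E)$ be the map $v+y\mapsto v+y+Bv$. The group of invertible lower triangular matrices is generated by the $u_B$ and by the lower triangular subgroups of $\GL(V)$ and $\GL(Y)$. The map $u_B$ fixes $f_{(0)}$ and adds $(1^{\otimes(m-1)}\otimes B)f_{(0)}$ to $f_{(1)}$.

When $f_{(0)}\in\Omega$, let $A(f)\in V^*\otimes Y=\Hom(V,Y)$ be the contraction of $f_{(0)}^*$ with the first $m-1$ legs of $f_{(1)}$. By (a), we have $A(u_Bf)=A(f)+B$. Set
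\[
\widehat f=u_{-A(f)}\,f .
\]
The map $f\mapsto\widehat f$ is invariant under the $u_B$ and equivariant under $\GL(V)\times\GL(Y)$. The component $\widehat f_{(j)}$ has degree at most $j$ in $A(f)$, so $P(f_{(0)})^j\,\widehat f_{(j)}$ is polynomial in $f$.

For $g\in\Omega$, set $\Sigma_g=\{f\,|\,f_{(0)}=g,\ A(f)=0\}$. Then $\widehat f\in\Sigma_{f_{(0)}}$, and $\widehat f=f$ on $\Sigma_g$. By (a), the contraction with $g^*$ maps $S^{m-1}V$ onto $V^*$. Its kernel $K_g$ thus has dimension $D_k-k$. Hence the components $f_{(1)},\ldots,f_{(m)}$ give $\GL(Y)$--equivariant isomorphisms
\begin{equation}\label{eq:slice}
\Sigma_g\;\cong\;(K_g\otimes Y)\oplus\bigoplus_{j=2}^m S^{m-j}V\otimes S^jY\;\cong\; W_k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:return}]
(i) Let $F\neq0$ have highest weight $\lambda$. Choose $f$ with $F(f)\neq0$ and $g=f_{(0)}\in\Omega$. Then $F(\widehat f)=F(f)\neq 0$. So the restriction of $F$ to $\Sigma_g\cong W_k$ is nonzero, and it has highest weight $\lambda_{>k}$ for $\GL(Y)$.

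(ii) Set $\tau=\lambda_{>k}$, $s=|\tau|$ and $\delta=\delta_k(\lambda)$. Fix a point $g\in\Omega$ at which the covariants of (b) form a basis. By \eqref{eq:slice}, some tableau function of shape $\tau$ is nonzero at a point $f^\circ\in\Sigma_g$. Let $e\leq s$ be the number of its factors. Each factor is obtained from a component $f_{(j)}$, $j\geq1$, by applying a linear form to the legs in $V$. Omit these linear forms, replace each $f_{(j)}$ with $\widehat f_{(j)}$, and contract the legs in $Y$ as before. We get a map
\[
f\longmapsto Q(f)\in V^{\otimes(me-s)},
\]
defined when $f_{(0)}\in\Omega$, with $Q(f^\circ)\neq0$. It is invariant under the $u_B$, it is equivariant under $\GL(V)$, and its coordinates have highest weight $\tau$ for $\GL(Y)$. Moreover $P(f_{(0)})^s\,Q(f)$ is polynomial.

Let $t=\lfloor(\lambda_k-ms)/L\rfloor$ and $\beta=(\lambda_1-tL,\ldots,\lambda_k-tL)$. Then $\beta$ is a partition with $ms\leq\beta_k<ms+L$. Since $m$ divides $L$ and $|\lambda|$, it divides $|\beta|+s$. Also $|\beta|\geq ms\geq me$. Therefore $|\beta|=me-s+me'$ for an integer $e'\geq0$, and
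\[
Q'(f)=Q(f)\otimes f_{(0)}^{\otimes e'}\in V^{\otimes|\beta|}
\]
is nonzero at $f^\circ$. Let $\psi$ be a nonzero linear form on $V^{\otimes|\beta|}$ of highest weight $\beta$. The tensor products of $|\beta|$ covariants of (b), evaluated at $g$, span $\End(V^{\otimes|\beta|})$. So we can choose $M_1,\ldots,M_{|\beta|}$ among these covariants in such a way that
\[
F(f)=P(f_{(0)})^{t}\;\psi\Big(\big(M_1(f_{(0)})\otimes\cdots\otimes M_{|\beta|}(f_{(0)})\big)\,Q'(f)\Big)
\]
is nonzero at $f^\circ$. This function is invariant under the $u_B$. It has highest weight $(\lambda_1,\ldots,\lambda_k)$ for $\GL(V)$ and $\tau$ for $\GL(Y)$. It is polynomial as soon as $t\geq s+20k|\beta|$, and then $\lambda\in\Sg$.

It remains to check this inequality. We have
\[
|\beta|\leq\sum_{i<k}(\lambda_i-\lambda_k)+k(ms+L)\leq 2mk^2(\delta+1).
\]
Hence $s+20k|\beta|$ is at most the integer $T=41mk^3(\delta+1)$. Finally
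\[
ms+LT\leq m\delta+82m^2k^4(\delta+1)\leq\lambda_k ,
\]
which gives $t\geq T$.
\end{proof}

\section{Covariants near the Fermat form}\label{sec:covariants}

This section proves Proposition \ref{prop:covariants}. All the computations take place at, or close to, the Fermat form
\[
\varphi=e_1^{\otimes m}+\cdots+e_k^{\otimes m}\in S^mV .
\]
We first need an invariant of small degree that does not vanish at $\varphi$. For odd $m$ this is a question about signs of Latin squares, as in \citet{Kumar} and \citet{BI2}. It is settled by a theorem of \citet{Glynn}, whose short proof we recall. The \emph{row sign} of a Latin square is the product of the signs of its rows.

\begin{lemma}[\citet{Glynn}]\label{lemma:Glynn}
If $n+1$ is a prime number, the sum of the row signs of the Latin squares of order $n$ is not zero.
\end{lemma}

\begin{proof}
This sum is the coefficient of $\prod_{i,j}y_{ij}$ in $\det(y_{ij})^n$. Work over an algebraically closed field of characteristic $p=n+1$. Linear substitutions preserve the ideal $(z_1^p,\ldots,z_n^p)$. They act on the top degree component of the quotient ring, which is spanned by $(z_1\cdots z_n)^n$, through a character of $\GL_n$. Diagonal matrices show that this character is $\det^n$. So $\det(y_{ij})^n$ is the coefficient of $(z_1\cdots z_n)^n$ in $\prod_i(\sum_j y_{ij}z_j)^n$. The coefficient of $\prod_{i,j} y_{ij}$ in it is $(n!)^n$, which is not zero modulo $p$.
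\end{proof}

\begin{lemma}\label{lemma:P}
There exist an integer $n$, with $k\leq n<2k$, and a polynomial $P$ fulfilling \eqref{eq:P} with $L=mn$, such that $P(\varphi)\neq0$.
\end{lemma}

\begin{proof}
By Bertrand's postulate we can choose $n$ in this range with $n+1$ prime. Let $G$ be a set of cells of the $n\times n$ square, with $k$ cells in each row and in each column. Attach a vector of $V$ to each cell of $G$. Let $R_i$ be the determinant of the $k$ vectors in row $i$, and $C_j$ that of the $k$ vectors in column $j$. Set $a=1$ if $m$ is odd and $a=2$ if $m$ is even. The product
\[
\prod_{i=1}^n R_i^{\,a}\;\prod_{j=1}^n C_j^{\,m-a}
\]
has degree $m$ in each vector. It therefore defines a multilinear form on $(S^mV)^{nk}$. Let $P_G(g)$ be the value of this form at $(g,\ldots,g)$. Then $P_G$ fulfills \eqref{eq:P} with $L=mn$.

As $m-a$ is even, $P_G(\varphi)$ is the sum of $\prod_i(\text{sign of row } i)^a$ over the fillings of $G$ with $1,\ldots,k$ that have no repetition in a row or a column. For even $m$ this is positive if $G$ is the set of the cells of a Latin square that have entries at most $k$.

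For odd $m$, group the Latin squares of order $n$ according to the set $G$ of their cells with entries at most $k$. Given $G$, the fillings of $G$ and of its complement are chosen independently. The row sign of the square is the product of the row signs of these two fillings and of a shuffle sign that depends only on $G$. So the sum in Lemma \ref{lemma:Glynn} is a linear combination of the numbers $P_G(\varphi)$, and one of them is not zero.
\end{proof}

Fix such a polynomial $P$. For $g\in\Omega$, define
\[
g^*=\frac{dP_g}{n\,P(g)}\in S^mV^* .
\]
This is a covariant with pole order at most $1$. For $1\leq a\leq m-1$, let $\Phi_a(g)\in\End(V^{\otimes a})$ be the contraction of $g$ with $g^*$ along $m-a$ legs.

Let $\xi\in\End(V)$ act on $S^mV$ as a derivation. Differentiating \eqref{eq:P} gives $\langle g^*,\xi g\rangle=m\tr\xi$. By symmetry of the legs, the left--hand side equals $m\tr(\xi\,\Phi_1(g))$. Hence $\Phi_1(g)$ is the identity. This proves (a).

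The diagonal matrices whose entries are $m$--th roots of unity fix $\varphi$, so they fix $\varphi^*$. Thus $\varphi^*$ is a combination of the $x_i^{\otimes m}$, and (a) gives $\varphi^*=\sum_i x_i^{\otimes m}$. It follows that $\Phi_a(\varphi)$ is the coordinate projection onto the span of the $e_i^{\otimes a}$.

For $2\leq a\leq m-2$, define two endomorphisms of $V^{\otimes m}$ depending on $g$, and a tensor:
\begin{gather*}
\Psi_a=1^{\otimes(a-1)}\otimes(1-\Phi_2)\otimes1^{\otimes(m-a-1)},
\qquad
\Pi_a=(\Phi_a\otimes\Phi_{m-a})\,\Psi_a,\\
\Gamma_a(g)=\Pi_a(g)\,\Psi_a(g)\,g\in V^{\otimes m}.
\end{gather*}
Then $\Gamma_a$ is a covariant with pole order at most $4$. For $h\in S^mV$ and $i\neq j$, let $h_a(i,j)$ be the coefficient of $e_i^{\otimes a}\otimes e_j^{\otimes(m-a)}$ in $h$. For $a<m/2$ and $i\neq j$, the $h_a(i,j)$ are independent coordinates on $S^mV$.

\begin{lemma}\label{lemma:expansion}
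For every $h\in S^mV$,
\[
\Gamma_a(\varphi+\varepsilon h)=\varepsilon\sum_{i\neq j}h_a(i,j)\;e_i^{\otimes a}\otimes e_j^{\otimes(m-a)}+O(\varepsilon^2).
\]
\end{lemma}

\begin{proof}
The map $\Pi_a(\varphi)$ is the coordinate projection onto the span of the tensors $e_i^{\otimes a}\otimes e_j^{\otimes(m-a)}$ with $i\neq j$. We have $\Psi_a(\varphi)\varphi=0$ and $\Pi_a(\varphi)\Psi_a(\varphi)=\Pi_a(\varphi)$. So the constant term vanishes, and the coefficient of $\varepsilon$ is
\[
\Pi_a(\varphi)\,h+\Pi_a(\varphi)\,\dot\Psi_a\,\varphi ,
\]
where $\dot\Psi_a$ is the derivative of $\Psi_a(\varphi+\varepsilon h)$ at $\varepsilon=0$. The operator $\dot\Psi_a$ acts only on the legs $a$ and $a+1$, which are neither the first nor the last. So $\dot\Psi_a\varphi$ is a combination of basis tensors whose first and last indices agree, and $\Pi_a(\varphi)$ sends it to zero.
\end{proof}

\begin{proof}[Proof of (b)]
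For $k=1$ take the identity. Let $k\geq2$. For $a=2$ and $a=4$, contract $\Gamma_{a+1}(g)\otimes\Gamma_a(g)$ with two copies of $g^*$, as follows.
\begin{itemize}
\item The first copy takes the legs $2,\ldots,a+1$ of $\Gamma_{a+1}$ and the last $m-a$ legs of $\Gamma_a$.
\item The second copy takes the last $m-a-1$ legs of $\Gamma_{a+1}$ and the first $a$ legs of $\Gamma_a$.
\end{itemize}
The first leg of $\Gamma_{a+1}$ and one leg of the second copy of $g^*$ remain free. We obtain a covariant $H_a:\Omega\to\End(V)$ with pole order at most $10$. By Lemma \ref{lemma:expansion} and the formula for $\varphi^*$,
\[
H_a(\varphi+\varepsilon h)=\varepsilon^2\sum_{i\neq j}h_{a+1}(i,j)\,h_a(j,i)\,E_{ij}+O(\varepsilon^3),
\]
where the $E_{ij}$ are the matrix units.

Since $5<m/2$, the coordinates $h_a(i,j)$ with $2\leq a\leq5$ can be prescribed freely. Take $h_3(i,i+1)=h_2(i+1,i)=1$ for all $i$ modulo $k$, take $h_5(1,2)=h_4(2,1)=1$, and set the others to zero. The coefficients of $\varepsilon^2$ in $H_2$ and $H_4$ are then the cyclic permutation matrix $C=\sum_iE_{i,i+1}$ and $E_{12}$. The products $C^iE_{12}C^j$, for $0\leq i,j<k$, are the $k^2$ matrix units. Hence the covariants $H_2^{\,i}H_4H_2^{\,j}$ form a basis of $\End(V)$ at $\varphi+\varepsilon h$ for small $\varepsilon\neq0$. Their pole order is at most $10(2k-1)$.
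\end{proof}

\begin{proof}[Proof of (c)]
For $2\leq a<m/2$, contract $\Gamma_a(g)\otimes\Gamma_a(g)$ with two copies of $g^*$. Each copy takes the first $a$ legs of one factor and the last $m-a$ legs of the other. We obtain a covariant $I_a:\Omega\to\CC$ with pole order at most $10$, and
\[
I_a(\varphi+\varepsilon h)=\varepsilon^2\sum_{i\neq j}h_a(i,j)\,h_a(j,i)+O(\varepsilon^3).
\]
These leading terms are nonzero quadratic forms in disjoint sets of coordinates, so they are algebraically independent. So are the $I_a$, because the homogeneous part of lowest degree of a relation between them would be a relation between the leading terms.

The number $u$ of admissible values of $a$ fulfills $m/3\leq u\leq m/2$. The monomials in the $I_a$ with all exponents less than $m^3$ are linearly independent. There are $m^{3u}\geq m^m$ of them, and their pole order is at most $10um^3\leq5m^4$.
\end{proof}

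\section{Generators of the plethysm semigroup, and obstructions}\label{sec:applications}

We can now bound the generators. The heights of the columns are divided into a few blocks, and each block is controlled by the columns that are higher.

\begin{proof}[Proof of Theorem \ref{thm:generators}]
Let the $L_k$ be given by Proposition \ref{prop:covariants}. We saw in Section \ref{sec:return} that $L_k\,\omega_k\in\Sg$. Call $\mu\in\Sg$ \emph{minimal} if none of the $\mu-L_k\,\omega_k$ is an element of $\Sg$. It is enough to bound the size of a minimal $\mu$.

Define $0=N_0<N_1<\cdots<N_q=N$ by
\[
N_i=\min(D_{N_{i-1}+1},\,N).
\]
Let $s_i$ be the number of boxes of $\mu$ in columns of height greater than $N_i$. Thus $s_q=0$ and $s_0=|\mu|$. We claim that
\begin{equation}\label{eq:claim}
c_k(\mu)<302\,m^3N_i^7\,(s_i+1)\qquad\text{whenever } N_{i-1}<k\leq N_i .
\end{equation}
Suppose that this fails for some $i$ and $k$. Build a partition $\nu$ from $\mu$ in two steps.
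\begin{itemize}
\item Delete $L_k$ columns of height $k$.
\item For each $j\leq N_i$ with $j\neq k$, delete columns of height $j$, in groups of $L_j$, as long as at least $ms_i$ of them remain after the deletion.
\end{itemize}
We check that $\nu$ fulfills the hypotheses of Theorem \ref{thm:return}(ii).

First, $m$ divides $|\nu|$, because it divides $|\mu|$ and all the $L_j$.

Second, $\mu_{>k}\in\Sr_k$ by Theorem \ref{thm:return}(i). Since $k>N_{i-1}$, we have $N_i\leq\min(D_k,N)$. So Lemma \ref{lemma:trim} applies to $\mu_{>k}$ with $h=N_i-k$. The long columns have at most $s_i$ boxes, and at most $ms_i$ short columns are protected. The partition $\nu_{>k}$ is obtained from $\mu_{>k}$ by deleting short columns, and at least $ms_i$ columns are kept of each height at which a deletion occurs. We may therefore delete only unprotected columns. Hence $\nu_{>k}\in\Sr_k$.

Third, $c_j(\nu)<ms_i+2mN_i$ for all $j\leq N_i$ other than $k$. Therefore
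\[
\delta_k(\nu)+1\leq s_i+1+N_i^2\,(ms_i+2mN_i)\leq3mN_i^3\,(s_i+1),
\]
and
\[
\nu_k\geq c_k(\mu)-L_k\geq300\,m^3N_i^7\,(s_i+1)\geq100\,m^2k^4\,(\delta_k(\nu)+1).
\]

We conclude that $\nu\in\Sg$. But $\mu-L_k\,\omega_k$ is the sum of $\nu$ and of partitions $L_j\,\omega_j$, so it is in $\Sg$ too. This contradicts the minimality of $\mu$, and proves \eqref{eq:claim}.

Summing $k\,c_k(\mu)$ over the block, and using $303\leq m^3$, we get
\[
s_{i-1}+1\leq m^6N_i^9\,(s_i+1).
\]
Consequently
\begin{equation}\label{eq:product}
|\mu|<\prod_{i=1}^q m^6N_i^9 .
\end{equation}
We have $N_1=1$ and $N_q=N$. If $q\geq3$ then $N_2=m$, and $N_i\geq N_{i-1}^2$ for $3\leq i\leq q-1$. So each of $N_2,\ldots,N_{q-1}$ is at least $m$, and their product is at most $N_{q-1}^2\leq N^2$. In all cases, the right--hand side of \eqref{eq:product} is at most $m^{12}\,(N^2)^{15}\,N^9=m^{12}N^{39}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstructions}]
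If $m\leq10$ then $r\geq N^m\geq\dim S^mE$. Then $\sigma_r=S^mE$, and there is nothing to prove. Let $m\geq11$, and let $R$ be the right--hand side of \eqref{eq:product}. We use only that
\begin{equation}\label{eq:r}
r\geq R+10\,m^5N^3,
\end{equation}
which follows from $r\geq(mN)^{40}$.

Let $\lambda\in\Sg$, written as in \eqref{eq:decomposition} with $|\mu|<R$. The functions of highest weight $\mu$ or $L_k\,\omega_k$ have degree at most $r$. By Remark \ref{rem:low}, the nonzero ones do not vanish identically on $\sigma_r$. Since $\sigma_r$ is irreducible, neither do their products. Hence every element of $\Sg$ occurs in $\CC[\sigma_r]$. To bound the multiplicity we distinguish two cases.

Suppose that $t_k\geq5m^4$ for some $k\geq2$. Multiply the covariants of Proposition \ref{prop:covariants}(c) by $P^{5m^4}$ and evaluate them at $f_{(0)}$. This gives $m^m$ linearly independent polynomials of highest weight $5m^4L_k\,\omega_k$. Their degree is at most $10m^4N^2\leq r$, so they remain independent on $\sigma_r$. The partition $\lambda-5m^4L_k\,\omega_k$ is in $\Sg$, so some function of this highest weight is nonzero on $\sigma_r$. Multiplying by it, we obtain $\mult_\lambda(\sigma_r)\geq m^m$.

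Suppose now that $t_k<5m^4$ for all $k\geq2$. Then $s=\lambda_2+\cdots+\lambda_N$ is at most $R+10m^5N^3\leq r$. Let $F\neq0$ have highest weight $\lambda$, and let $z$ be the coefficient of $e_1^{\otimes m}$ in $f$. Each of the other coordinates of $f$ contributes at least $1$ to $s$. So every monomial of $F$ has degree at most $s$ in these other coordinates. Therefore $F$ is the product of a power of $z$ and of a homogeneous polynomial of degree at most $s$. By Remark \ref{rem:low} and irreducibility, $F$ is nonzero on $\sigma_r$. Thus $\mult_\lambda(\sigma_r)=a_\lambda$.
\end{proof}

Models of computation usually involve more variables than the form to be computed. This makes no difference.

\begin{corollary}\label{cor:models}
Let $f$ be a form of degree $m$ in $N$ variables, let $M\geq N$, and let $X$ be the closure of the $\GL_M$--orbit of $f$ in $S^m\CC^M$. Let $Z\subset S^m\CC^M$ be any closed $\GL_M$--stable set that contains all sums of $r$ powers of linear forms, where $r\geq(mN)^{40}$. Then
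\[
\mult_\lambda(Z)\geq\min\big(\mult_\lambda(X),\,m^m\big)
\]
for all partitions $\lambda$ with at most $M$ parts. In particular, there is no occurrence obstruction to the inclusion $X\subset Z$.
\end{corollary}

\begin{proof}
Each point of the orbit lies in $S^mE'$ for a subspace $E'$ of dimension $N$. So if $\lambda$ has more than $N$ parts, all tableau functions of shape $\lambda$ vanish on $X$. Otherwise these functions depend only on the first $N$ coordinates, and they are the tableau functions on $S^m\CC^N$. Then $\mult_\lambda(X)\leq a_\lambda$. Since $Z$ contains $\sigma_r\subset S^m\CC^N$, we also have $\mult_\lambda(Z)\geq\mult_\lambda(\sigma_r)$, and Theorem \ref{thm:obstructions} applies.
\end{proof}

The corollary covers the orbit closures of $\tr(A^m)$ and of $\tr(A_1\cdots A_m)$ for generic $r\times r$ matrices. Indeed, substituting the diagonal matrix with entries $\ell_1,\ldots,\ell_r$ for all the matrices gives $\ell_1^m+\cdots+\ell_r^m$. It also covers the closures of the sets of forms computed by algebraic branching programs of width $r$, and by formulas or circuits large enough to compute such a sum.

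For the $m\times m$ permanent with $m\geq11$ we have $N=m^2$ and $(N_1,N_2,N_3)=(1,m,m^2)$. Then $R=m^{45}$, and by \eqref{eq:r} the conclusion holds as soon as $r\geq m^{46}$. Occurrence obstructions do not even prove that $x_1\cdots x_m$ has superpolynomial border Waring rank, although partial derivatives give the lower bound $\binom{m}{\lfloor m/2\rfloor}$.

We have not tried to optimize the exponents. Our results leave open the existence of multiplicity obstructions in which both multiplicities are at least $m^m$. They also say nothing about bounds below the polynomial threshold, such as those sought for matrix multiplication by \citet{BI1}.

\end{document}
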